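\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cod}{\mathcal{A}_e\mbox{-}\mathrm{codim}}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}

\title{Multiple points and Mond's conjecture in corank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mond conjectured that the $\mathcal A_e$-codimension of a germ
$(\C^n,S)\to(\C^{n+1},0)$ with $n\le 14$ is at most its image Milnor number,
with equality in the weighted homogeneous case. We decide the conjecture for
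germs of corank two: it is true for $n\le7$ and false for every $8\le n\le14$.
For $n=8$ we determine the missing term, which is three times the length of the
scheme of $\Sigma^{2,2}$ points. The proof compares multiple-point manifolds
with Hilbert schemes of points in the plane.
\end{abstract}

\section{Introduction}

The multiple points of a map are closely tied to its singular points.
Sz\H ucs~\cite{Sz} proved that the $r$-fold points of an immersion and the
$\Sigma^{1_{r-1}}$ points of its projection form cobordant manifolds, and
Lippner~\cite{Li} obtained the cobordism from the way in which multiple-point
manifolds close up along the singular set. For holomorphic germs the central
question of this kind is Mond's conjecture~\cite{Mo1}. It predicts that the
homology created by the multiple points of a stable perturbation bounds the
number of deformation parameters of the singularity. Precisely, an
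$\mathcal A$-finite germ $f:(\C^n,S)\to(\C^{n+1},0)$ with $n\le14$ should satisfy
\[ \cod(f)\le\mu_I(f), \]
with equality if $f$ is weighted homogeneous.

This is known for $n\le2$ by the work of de Jong, van Straten and
Mond~\cite{JS,Mo1,Mo2}. Fern\'andez de Bobadilla, Nu\~no-Ballesteros and
Pe\~nafort Sanchis~\cite{FNP} reduced the conjecture to the Cohen--Macaulay
property of a Jacobian module, and Rim\'anyi~\cite{Ri} recently proved it for
monogerms of corank one with $n=3$.

Projected immersions have corank one, so the points of a fibre collide along a
line. What happens when they can collide in a plane? We answer this for every
$n$ in the range of the conjecture. In the statement $\sigma(f)$ is the length
of the scheme of $\Sigma^{2,2}$ points of $f$ (see Definition~\ref{sigma}).

\begin{thm}\label{main}
Let $f:(\C^n,S)\to(\C^{n+1},0)$ be $\mathcal A$-finite, of corank at most two.
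\begin{enumerate}
\item If $n\le7$, then $\cod(f)\le\mu_I(f)$, with equality if $f$ is weighted
homogeneous.
\item If $n=8$, then
\[ \cod(f)\le\mu_I(f)+3\sigma(f), \]
with equality if $f$ is weighted homogeneous.
\item For every $8\le n\le14$ there are weighted homogeneous
$\mathcal A$-finite monogerms $f$ of corank two with $\cod(f)>\mu_I(f)$.
\end{enumerate}
\end{thm}

Thus for $n=8$ a weighted homogeneous germ of corank two satisfies the
conjecture exactly when it has no $\Sigma^{2,2}$ point, and our examples show
that the excess can be arbitrarily large. We do not determine the excess for
$n>8$, and we do not treat germs of higher corank.

Several ideas in the proof come from earlier work. Damon and Mond~\cite{DM}
proved the analogous statement for discriminants using freeness of the
logarithmic vector fields. We replace freeness by the bound
$\pd\Omega^p(\log D)\le p$. This is the tameness condition used for critical sets
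of arrangements in~\cite{CDFV}, and a relative of sliding depth~\cite{HVV}.
Alternating forms on multiple-point spaces were used by Goryunov and
Mond~\cite{GM}, and Hilbert schemes entered multiple-point theory with
Kleiman~\cite{Kl}. Our computations rest on Haiman's vanishing
theorem~\cite{Ha2}.

\section{Definitions and notation}

All maps are holomorphic, and we identify germs with small representatives.
The corank of a multigerm is the largest corank of its branches. The
$\mathcal A_e$-codimension of $f$ is the number of parameters of a miniversal
unfolding. The image of a stable perturbation is a wedge of $n$-spheres, and
$\mu_I(f)$ is their number. We use the basic theory of stable maps as
in~\cite{MN}. In particular, stable maps are transverse to all contact classes,
and a stable germ is determined up to trivial unfolding by its local algebra
and relative dimension. For $n\le14$ there are finitely many stable multigerms
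$\C^n\to\C^{n+1}$, all weighted homogeneous.

\begin{dfn}\label{sigma}
A branch of corank at most two can be written as
\[ (x,t)\mapsto(p_1(x,t),p_2(x,t),p_3(x,t),t),\qquad x\in\C^2 .\]
Let $\Sigma(f)$ be the subscheme of the source defined by the first and second
partial derivatives of the $p_i$ with respect to $x$. It parametrizes the points
at which the fibre contains $\mathrm{Spec}\,\C[x]/\fm^3$, so it is independent
of the coordinates. For a stable map it is smooth of codimension $15$, or
empty. For an $\mathcal A$-finite germ with $n\le14$ it is therefore finite, and
$\sigma(f)$ denotes its length.
\end{dfn}

From now on $F:X\to Y$ is a finite stable map of corank at most two, with
$\dim Y=m=\dim X+1$. Its image is the divisor $D=\{G=0\}$, where $G$ is reduced,
and $\Sigma=\Sigma(F)$.

\begin{dfn}
Given coordinates $(y_1,\dots,y_\nu,u_1,\dots,u_r)$ on $Y$, with $\nu\ge2$, the
\textit{Jacobian module} is
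\[ M=\frac{(G)+J(G)}{(\partial G/\partial y_1,\dots,\partial G/\partial y_\nu)},\]
where $J(G)$ is generated by all partial derivatives of $G$.
\end{dfn}

\begin{lem}[{\cite[\S\S3--6]{FNP}}]\label{fnp}
Let $F$ be a stable unfolding, with parameters $u$, of an $\mathcal A$-finite
germ $f$ with $2\le n\le14$, so that $\nu=n+1$. Then $M$ is a finite
$\C\{u\}$-module of rank $\mu_I(f)$, and for general $u$ its support misses $D$.
Moreover $\cod(f)\le\dim M/uM$, with equality if $f$ is weighted homogeneous.
\end{lem}

\begin{dfn}
Let $L^p=\Omega^p_Y(\log D)$ be the sheaf of meromorphic $p$-forms $\omega$ for
which $G\omega$ and $Gd\omega$ are holomorphic~\cite{Sa}. These sheaves are
reflexive. They are closed under wedge products, and under contraction with the
sheaf $\Theta$ of vector fields tangent to $D$. We have $L^m\cong\cO_Y$ and
$L^{m-1}\cong\Theta$.
\end{dfn}

\begin{dfn}
Let $Y^0\subset Y^1\subset Y$ be the open sets over which $F$ has corank zero,
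respectively at most one, and let $j:Y^1\to Y$ be the inclusion. The complement
of $Y^0$ has codimension at least $3$. Over $Y^1$ let $\hat X_k\subset X^k$ be
the closure of the set of $k$-tuples of distinct points with a common image. It
is a submanifold of dimension $m-k$, finite over $Y^1$~\cite{MM}. We write
$A_k^q$ for the part of the direct image of $\Omega^q_{\hat X_k}$ on which $S_k$
acts by the sign character.
\end{dfn}

\begin{dfn}
Put $V=\C^2$ and $U=\C^3$. Let $H_k$ be the Hilbert scheme of $k$ points in $V$.
Let $B$ be its tautological bundle, with fibre $\cO_Z$ at $Z$, and put
$\cO(1)=\det B$. We embed $X$ in $V'\times Y$ as the zero set of a submersion
$P:V'\times Y\to U$, where $V'\subset V$ is a disjoint union of balls, one for
each branch. Then $P$ defines a section of $U\otimes B$. Its zero scheme
$H_k(F)\subset H_k\times Y$ parametrizes subschemes of length $k$ of the fibres
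of $F$. The projection $\pi:H_k(F)\to Y$ is proper.
\end{dfn}

We write $\pd$ for projective dimension over the local rings of $Y$, and
$\Ext^i(N)$ for $\Ext^i(N,\cO_Y)$. For a complex $N$, $\pd N\le d$ means that
$\Ext^i(N)=0$ for $i>d$. Two standard facts are used repeatedly. A free complex
in homological degrees $0,\dots,d$ is exact in positive degrees if this holds
outside codimension $d$ (the acyclicity lemma). Removing an analytic set along
which a coherent sheaf has depth at least $d$ does not change its cohomology in
degrees at most $d-2$.

\section{Proof of the theorem}

\subsection{Preparations}

Everything will follow from a statement about stable maps.

\begin{lem}\label{mainlemma}
Suppose that the support of $M$ has codimension at least $\nu$.
\begin{enumerate}
\item If $\nu\le8$, then $\pd M\le\nu$.
\item If $\nu=9$, then there is an exact sequence
$0\to F_*\cO_\Sigma^{\,3}\to M\to\bar M\to0$ with $\pd\bar M\le9$.
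\end{enumerate}
\end{lem}

Let us deduce parts 1 and 2 of Theorem~\ref{main}. The case $n=1$
is~\cite{Mo2}, so we take $F$ as in Lemma~\ref{fnp}. A finite $\C\{u\}$-module
with $\pd\le\nu$ over $\cO_Y$ has depth at least $r$, hence is free over
$\C\{u\}$. For $n\le7$ this gives $\dim M/uM=\mu_I(f)$. For $n=8$ the module
$F_*\cO_\Sigma$ has dimension less than $r$, so $\bar M$ is free of rank
$\mu_I(f)$. The sequence then splits over $\C\{u\}$, and
\[ \dim M/uM=\mu_I(f)+3\dim\cO_\Sigma/u\cO_\Sigma=\mu_I(f)+3\sigma(f).\]
Lemma~\ref{fnp} finishes the argument. Part 3 is deduced in
section~\ref{examples}.

To prove Lemma~\ref{mainlemma} we resolve $M$ by logarithmic forms, and filter
these by their residues on multiple-point manifolds. The graded pieces extend
over the corank two locus as direct images of vector bundles on $H_k(F)$. The
computation of these direct images is independent of the rest, and is postponed
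to section~\ref{computations}. We first construct the filtration and the
bundles.

Over $Y^0$ the divisor $D$ has normal crossings. There $L^p$ has Deligne's
weight filtration~\cite{De}, with $W_0=\Omega^p_Y$, $W_p=L^p$ and residue
isomorphisms $\Res_k:W_k/W_{k-1}\to A_k^{p-k}$. Let $W_kL^p$ be the sheaf of
logarithmic forms on $Y$ whose restriction to $Y^0$ lies in $W_k$.

\begin{lem}\label{residues}
For $k\ge1$ the sequence $0\to W_{k-1}L^p\to W_kL^p\to A_k^{p-k}\to0$ is exact
on $Y^1$. Locally on all of $Y$, every alternating form on $\hat X_k$ that is the
restriction of a holomorphic form on $X^k$ is the residue of a section of
$W_kL^p$.
\end{lem}

\begin{proof}
For $k=1$ the sequence $0\to\Omega_Y^p\to W_1L^p\to F_*\Omega_X^{p-1}\to0$ is
exact on $Y^0$. It remains exact on $Y$, since the complement of $Y^0$ has
codimension at least $3$ and its preimage in $X$ has codimension at least $2$.

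Let $k\ge2$. We first show that residues have no poles on $\hat X_k$. The only
divisors to consider are the diagonals. At a general point of a diagonal, $F$ is
a trivial unfolding of a Whitney umbrella together with $k-2$ transverse
immersions. Taking residues along these $k-2$ sheets gives a form which is
logarithmic along the umbrella, by reflexivity. So we may assume that $k=2$ and
$G=c^2-a^2b$, the other coordinates being parameters. On $\hat X_2$ we have
$a=c=0$ and $b=z^2$. The double residue of $\omega=da\wedge db\wedge dc/G$ is a
constant times $dz$. A logarithmic $2$-form is $\iota_\xi\omega$ with
$\xi\in\Theta$, and its residue is a constant times $\xi(b)/z$. This is
holomorphic because $\xi$ vanishes at the pinch point.

Now let $\eta_1,\dots,\eta_k$ be forms on $X$, and choose $\omega_i\in W_1$ with
residue $\eta_i$. Then $\omega_1\wedge\dots\wedge\omega_k$ lies in $W_k$. Up to
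sign, its residue is the alternation of the exterior product of the pull-backs
of the $\eta_i$ from the $k$ factors. As $F$ is finite, such products generate
all restrictions of forms on $X^k$. This proves the second assertion. It implies
surjectivity over $Y^1$, where $\hat X_k$ is a submanifold of $X^k$.
\end{proof}

On $H_k(F)$ consider the bundle map
\begin{equation}\label{dP}
(V\otimes B)\oplus TY\to U\otimes B,\qquad
(v\otimes\varphi,\eta)\mapsto\varphi\,\partial_vP+\partial_\eta P .
\end{equation}
Mather's criterion for stability says that this map is onto when $B$ is
replaced by the algebra of the whole fibre. Hence it is onto. Let $\cT$ be its
kernel, and put
\[ \cE_k^q=\cO(1)\otimes{\textstyle\bigwedge^q}\cT^* .\]

\begin{lem}\label{hilb}
The scheme $H_k(F)$ is smooth of dimension $m-k$, with canonical bundle
$\cO(3)$. Moreover
\[ j_*A_k^q=\pi_*\cE_k^q,\qquad R^1j_*A_k^q=R^1\pi_*\cE_k^q .\]
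\end{lem}

\begin{proof}
Vector fields on $V$ induce vector fields on $H_k$, which gives a map
$V\otimes B\to TH_k$. The map~\eqref{dP} is the derivative of the defining
section of $H_k(F)$ in these directions and in those of $Y$. So $H_k(F)$ is
smooth, and it is transverse to every stratum of $H_k$ that is invariant under
local automorphisms of $V$. The canonical bundle of $H_k$ is trivial, so that of
$H_k(F)$ is $\det(U\otimes B)=\cO(3)$.

Over $Y^1$ the fibres of $F$ are curvilinear and $H_k(F)=\hat X_k/S_k$. On
reduced subschemes $\cT$ is the tangent bundle, and
$\varphi_1\wedge\dots\wedge\varphi_k\mapsto\det(\varphi_a(x_b))$ identifies
$\cE_k^q$ with the bundle of alternating $q$-forms. At a general point of the
discriminant the quotient map is $(z,w)\mapsto(z^2,w)$, and $\cO(1)$ is
generated by $z$. There $V\otimes B$ is the logarithmic tangent bundle of the
discriminant in $H_k$ (compare~\cite{St}), as the fields
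$\partial_1,x_1\partial_1,\partial_2,x_1\partial_2$ show on the schemes
$x_1^2=\varepsilon$, $x_2=0$. So $\cT^*$ has the basis $dz/z,dw$, and $\cE_k^q$
again consists of the alternating forms. Two vector bundles identified outside
codimension two agree, hence $\pi_*\cE_k^q=A_k^q$ on $Y^1$.

Since $\pi$ is finite over $Y^1$, it remains to show that
$\pi^{-1}(Y\setminus Y^1)$ has codimension at least $3$. The punctual Hilbert
scheme of length $l$ is irreducible of dimension $l-1$~\cite{Br}. Therefore
non-curvilinear schemes have codimension at least $3$ in every $H_l$, and by
transversality in $H_l(F)$. Suppose that $Z$ lies in a fibre with a corank two
point $x$. The union $Z'$ of $Z$ and $\mathrm{Spec}\,\cO/\fm_x^2$ is a
non-curvilinear subscheme of that fibre, of some length $k+e$. These $Z'$ form a
family of dimension at most $m-k-e-3$. The scheme $Z$ is determined by $Z'$, $x$
and $e$, unless it is curvilinear of length at least two at $x$. In that case
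$e=1$, and $Z$ is given by a line in the two-dimensional socle of $Z'$ at $x$.
So the schemes $Z$ form a family of dimension at most $m-k-3$.
\end{proof}

One stable germ will play a special role. Let
\[ P_0(x)=(x_1^2x_2,\ x_1x_2^2,\ x_1^3-x_2^3).\]
The span of these cubics has open $GL_2$-orbit among three-dimensional spaces of
binary cubics, and $\fm\cdot(P_0)=\fm^4$. Put $F_0(x,a)=(P_0(x)+a(x),a)$. Here
$a$ runs over the sum of the linear maps $V\to U$ and a complement of
$\langle\partial_1P_0,\partial_2P_0\rangle$ in the quadratic maps. The map
$F_0:\C^{15}\to\C^{16}$ is stable, and $\Sigma(F_0)$ is the origin. We give $x$
weight $1$ and the components of $P$ weight $3$, so all coordinates have
positive weight. By transversality, over a general point of any component of
$F(\Sigma)$ the map $F$ is a trivial unfolding of $F_0$.

\subsection{Proof of Lemma~\ref{mainlemma}}

\paragraph{A complex of logarithmic forms.}
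Put $\alpha_0=dG/G$ and $\alpha_i=du_i$ for $1\le i\le r$. The surjection
$\cO^{r+1}\to M$, $(c_i)\mapsto c_0G-\sum_{i\ge1}c_i\,\partial G/\partial u_i$,
identifies $M$ with the cokernel of $(\alpha_0,\dots,\alpha_r):\Theta\to\cO^{r+1}$.
Also $\pd\Theta\le1$. Indeed $\Theta$ is the module of liftable vector fields, so
stability gives an exact sequence
\[ 0\to\Theta\to TY\oplus F_*TX\to F_*F^*TY\to0 \]
whose last two terms have depth at least $m-1$.

Let $E_a$ be the space of forms of degree $a$ in variables
$\epsilon_0,\dots,\epsilon_r$. Consider the complex of Buchsbaum--Rim type
\begin{equation}\label{BR}
0\to L^0\otimes E_{\nu-2}\to L^1\otimes E_{\nu-3}\to\dots\to L^{\nu-2}
\to L^{m-1}\to(L^m)^{r+1}.
\end{equation}
The maps up to $L^{\nu-2}$ are $\sum\alpha_i\wedge\partial/\partial\epsilon_i$.
The next is the product with $\alpha_0\wedge\dots\wedge\alpha_r$, and the last is
$\omega\mapsto(\alpha_i\wedge\omega)_i$. The cokernel at the right end is $M$, and
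for $p\le\nu-2$ the term containing $L^p$ has homological degree $\nu-p$.

The complex is exact wherever $M=0$. At such a point there are $\xi_i\in\Theta$
with $\alpha_l(\xi_i)=\delta_{il}$. Hence
$L^\bullet=\bigwedge^\bullet\langle\alpha_0,\dots,\alpha_r\rangle\otimes N^\bullet$,
where $N^\bullet$ is the common kernel of the contractions with the $\xi_i$, and
$N^p=0$ for $p\ge\nu$. By the polynomial Poincar\'e lemma, the part
of~\eqref{BR} up to $L^{\nu-2}$ is a resolution of $N^{\nu-2}$. Furthermore
\[ L^{m-1}=({\textstyle\bigwedge^{r+1}}\otimes N^{\nu-2})\oplus
({\textstyle\bigwedge^{r}}\otimes N^{\nu-1}).\]
The first summand is the isomorphic image of $N^{\nu-2}$, and the second maps
isomorphically onto the last term.

\paragraph{The case $\nu\le8$.}
Let $p\le6$. By Lemma~\ref{hilb} and Theorem~\ref{directimages} below, the
sheaves $R^1j_*A_k^{p-k}$ vanish. We apply $j_*$ to the sequences of
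Lemma~\ref{residues}. By induction on $k$ we get $R^1j_*W_k=0$ and exact sequences
\begin{equation}\label{filt}
0\to W_{k-1}L^p\to W_kL^p\to\pi_*\cE_k^{p-k}\to0
\end{equation}
on $Y$. Theorem~\ref{directimages} also gives $\pd\pi_*\cE_k^{p-k}\le p$. Therefore
\begin{equation}\label{tame}
\pd L^p\le p\qquad\mbox{for }p\le6 .
\end{equation}
If $\nu\le8$, it follows that~\eqref{BR} is quasi-isomorphic to a free complex
in degrees $0,\dots,\nu$. Its homology is supported in codimension at least $\nu$.
By the acyclicity lemma it resolves $M$, and part 1 is proved.

\paragraph{The sheaf $L^7$.}
Put $\cR=R^1\pi_*\cE_3^4$. By Theorem~\ref{directimages} it is isomorphic to
$F_*\cO_\Sigma^{\,3}$, so it is Cohen--Macaulay of codimension $16$, or zero. For
$p=7$ the induction above still gives~\eqref{filt} for $k\le3$, and it gives an
inclusion $R^1j_*W_3\subset\cR$. It also shows that $Q=j_*(L^7/W_3)$ is filtered
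by the sheaves $\pi_*\cE_k^{7-k}$ with $k\ge4$. In particular $\pd Q\le7$.

We claim that $L^7\to Q$ is onto. Its cokernel is a subsheaf of $\cR$, so it is
enough to check this at a general point of each component of $F(\Sigma)$. For a
trivial unfolding, $L^7$ is a direct sum of pull-backs of the sheaves $L^p$ with
$p\le7$, compatibly with $W$. So we may take $F=F_0$. Then everything is graded,
and by Theorem~\ref{weights} the cokernel is concentrated in weight $3$. Take a
section of $Q$ of weight $3$. By Theorem~\ref{weights} and Lemma~\ref{residues},
its highest residue is the residue of a logarithmic form, which we may take of
weight $3$. Subtracting this form and repeating, we lift the section to $L^7$.
This proves the claim.

The fibres of $H_2(F)\to Y$ have dimension at most one. Grothendieck duality
thus gives $\pd\pi_*\cE_2^5\le3$, and so $\pd W_2L^7\le3$. Since $\pd Q\le7$ and
$\pd R\pi_*\cE_3^4\le7$, we obtain
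\begin{equation}\label{ext}
\Ext^i(L^7)\cong\Ext^i(W_3L^7)\cong\Ext^i(\pi_*\cE_3^4)\cong\Ext^{i+2}(\cR)
\qquad\mbox{for }i\ge8 .
\end{equation}
The last isomorphism comes from the triangle
$\pi_*\cE_3^4\to R\pi_*\cE_3^4\to\cR[-1]$.

\paragraph{The case $\nu=9$.}
Let $K'$ be the cokernel of $L^5\otimes E_2\to L^6\otimes E_1$, and let $K$ be
the kernel of $\Theta\to\cO^{r+1}$. By~\eqref{tame} and the acyclicity lemma, the
part of~\eqref{BR} up to $L^6\otimes E_1$ resolves $K'$, and $\pd K'\le6$. The
sequence
\[ 0\to K'\to L^7\to K\to0 \]
is exact off the support of $M$. Along that support $K'$ has depth at least $3$,
and $L^7$ and $K$ are reflexive. So the sequence is exact everywhere. Using
$\pd\Theta\le1$ and~\eqref{ext} we find
\[ \Ext^i(M)\cong\Ext^{i-2}(K)\cong\Ext^{i-2}(L^7)\cong\Ext^i(\cR)
\qquad\mbox{for }i\ge10 .\]
Hence $R\mathrm{Hom}(M,\cO)$ has at most two nonzero cohomology modules, namely
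$N=\Ext^9(M)$ and $\Ext^{16}(\cR)$. Dualizing its truncation triangle gives a
triangle
\[ \cR\to M\to R\mathrm{Hom}(N,\cO)[9].\]
The last term has no cohomology in negative degrees, because $N$ has codimension
at least $9$. The long exact sequence shows that $\cR\to M$ is injective with
cokernel $\bar M=\Ext^9(N)$, and that $\Ext^i(N)=0$ for $i\ne9$. Dualizing a free
resolution of $N$ of length $9$ gives $\pd\bar M\le9$. \qed

\subsection{The counterexamples}\label{examples}

Fix $8\le n\le14$ and large pairwise coprime integers $d_1,d_2,d_3$. Let
\[ h(x,t)=(h_1(x,t),h_2(x,t),h_3(x,t),t),\qquad x\in\C^2,\ t\in\C^{n-2},\]
where $h_i$ is a general form of degree $d_i$. Rim\'anyi~\cite{Ri} uses the
analogous germs in corank one.

\begin{lem}
The germ $h$ is $\mathcal A$-finite.
\end{lem}

\begin{proof}
Consider the open set of those $h$ for which no two of the forms $h_i(x,0)$ have
a common nonzero root. For such $h$ we have $h^{-1}(0)=\{0\}$, and every other
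point of the image has trivial stabilizer in $\C^*$. Hence every other fibre of
$h$ embeds, as a scheme, in $\mathbb P^{n-1}$.

Fix a jet order $k$ and a number $l$ of points in such a fibre, with local
algebras $Q_1,\dots,Q_l$. Modulo motions of the points, the normal space to the
contact class of the multijet is a quotient of
$\bigoplus_a(Q_a/\fm^{k+1})^3$. Forms of degree at least $l(k+1)$ map onto
$\bigoplus_aQ_a/\fm^{k+1}$. So for large $d_i$ the family of all these $h$ is
transverse, away from the origin, to the contact classes of multijets with a
common target and $k,l\le n+2$. By Sard's theorem a general $h$ is transverse to
any finite collection of contact-invariant strata. In the nice dimensions this
implies local stability, as in~\cite{Ma}. Thus $h$ is stable away from the
origin, and it is $\mathcal A$-finite by the Mather--Gaffney criterion.
\end{proof}

For $n=8$ the ideal of $\Sigma(h)$ lies in $\fm^{\min d_i-2}$. So $\sigma(h)$ is
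positive and tends to infinity with the degrees, and part 2 of the theorem
applies. For general $n$ we argue as follows.

Let $F$ be the unfolding of $h$ that adds to $h_1,h_2,h_3$ all polynomials
without constant term, up to a degree so large that $F$ is stable. Write
$(y,u)$ for the coordinates of its target $Y$. For $\nu\le n+1$ introduce further
parameters $b_1,\dots,b_\nu\in\C^m$ near $0$. Put $\xi_i=\partial/\partial y_i+b_i$,
and on $Y\times\C^{m\nu}$ let
\[ M_\nu=((G)+J(G))/(\xi_1G,\dots,\xi_\nu G).\]
In the coordinates $(y',u',b)$ defined by
$(y,u)=(y',u')+\sum_{i\le\nu}y_i'b_i$ we have $\xi_i=\partial/\partial y_i'$. So
$M_\nu$ is a Jacobian module of $F\times\mathrm{id}$, and $M_{n+1}$ belongs to a
stable unfolding of $h$.

Suppose that $\cod(h)\le\mu_I(h)$. By Lemma~\ref{fnp}, $M_{n+1}$ is then free over
the ring of parameters. Its submodule killed by $G$ has rank zero, and therefore
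vanishes. So $G$ is not a zero divisor on $M_{n+1}$ at any point near the origin.
We show that this is false.

The support of $M_9$ has codimension at least $9$. Off $D$ we have $dG\ne0$, so
the equations $\xi_iG=0$ are independent. Outside codimension $9$ in $Y$, the
divisor $D$ is a locally finite union of strata along which $F$ is a trivial
unfolding of a weighted homogeneous germ. On such a stratum, of codimension
$e\le8$, the module $M_9$ vanishes wherever $\xi_1,\dots,\xi_9$ span the normal
space. This follows from the Euler relation and Nakayama's lemma. The spanning
condition fails only in codimension $10-e$ in the space of the $b_i$. Hence
Lemma~\ref{mainlemma} applies to $M_9$.

Let $w\in Y$ be the point with $y=0$ at which $h_i$ has been replaced by
$h_i+\varepsilon^{d_i-3}P_{0,i}(x)$, for a small $\varepsilon\ne0$. All these maps
are equivalent by rescaling. For general $h$ their only zero is the origin,
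since there are three equations on $\C^2\setminus\{0\}$. Thus over $w$ the map $F$
is a trivial unfolding of $F_0$, and the trivial directions are those tangent to
$F(\Sigma)$. By Lemma~\ref{mainlemma}, the stalk of $M_9$ at $(w,0)$ contains a
nonzero element killed by $G$.

At the point of $X$ over $w$ the $t$-directions are tangent to $\Sigma$, because
$d_i\ge4$. So $\partial/\partial y_i$ is a trivial direction at $w$ for $i\ge4$.
Extend it to a vector field tangent to $D$, and subtract a multiple of the Euler
field of $F_0$. We obtain a field $\eta_i$ with
$\eta_i(w)=\partial/\partial y_i$ and $\eta_iG=0$. Restriction to the submanifold
$\{\xi_i=\eta_i\mbox{ for }i\ge10\}$ is a left inverse of the natural map
$M_9\to M_{n+1}$ of stalks at $(w,0)$. So $G$ is a zero divisor on $M_{n+1}$
there. This contradiction proves part 3 of Theorem~\ref{main}. \qed

\section{Local computations}\label{computations}

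We grade all cohomology groups on $H_k$ by giving the linear functions on $V$
weight $1$. We need three known facts.
\begin{itemize}
\item The fibres of $H_k\to\Sym^kV$ have dimension at most $k-1$~\cite{Br}. So
coherent sheaves on $H_k$ have no cohomology in degrees $i\ge k$.
\item $H^i(H_k,B^{\otimes l})=0$ for $i>0$ and $l\ge0$~\cite{Ha2}. The same then
holds for tensor products of exterior powers of $B$.
\item The nested Hilbert scheme $H'$ of pairs $Z_{k-1}\subset Z_k$ is smooth of
dimension $2k$. Its map $\phi$ to $H_{k-1}\times V$ is the projectivization of the
universal ideal $I$, with tautological bundle $\cL=\ker(B_k\to B_{k-1})$
\cite{ES,Ha1}. Its map $\psi$ to $H_k$ satisfies $R\psi_*\cO=B$, because it
resolves the universal family, which has rational singularities~\cite{So}.
\end{itemize}
The ideal $I$ has a locally free resolution of length one. This presents $H'$ as
the zero locus of a regular section on a projective bundle. The Koszul complex
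gives $R\phi_*\cL^a=\Sym^aI$ for $a\ge0$, where the symmetric power is derived.
Both $\phi$ and $\psi$ have relative canonical bundle $\cL^{-1}$. By duality,
\[ R\psi_*\cL^{-1}=B^*,\qquad R\phi_*\cL^{-1-a}=\Sym^aI^\vee\quad(a\ge0).\]
Finally, the Koszul resolution of the universal subscheme represents $I$ and its
derived dual by the following complexes in degrees $-1,0,1$:
\begin{align*}
I&=[\,B\otimes\det V^*\to(B\otimes V^*)\oplus\cO\to B\,],\\
I^\vee&=[\,B^*\to(B^*\otimes V)\oplus\cO\to B^*\otimes\det V\,].
\end{align*}

\begin{lem}\label{recursion}
Let $\Lambda=\bigwedge^{a_1}B^*\otimes\dots\otimes\bigwedge^{a_w}B^*$ with all
$a_i\ge1$, and put $N=\sum a_i$. Write $H^i$ for $H^i(H_k,\cO(1)\otimes\Lambda)$.
\begin{enumerate}
\item If $w\le2$, then $H^i=0$ for $i>0$.
\item If $N\le6$, then $H^i=0$ for $i>\max(N-3,w-2,0)$.
\item If $4\le N\le6$, the weights of $H^i$ are at least $-i-\max(w-2,0)-(N-4)$.
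\end{enumerate}
\end{lem}

Part 1 also follows from a formula of Krug~\cite{Kr}.

\begin{proof}
If $k=1$ or $N=0$, there is only $H^0$ and its weights are nonnegative. Otherwise
we descend from $k$ to $k-1$. On $H'$ there is an exact sequence
$0\to B_{k-1}^*\to B_k^*\to\cL^{-1}\to0$. It gives maps
\[ {\textstyle\bigwedge^a}B^*\to
R\psi_*(\cL^{-1}\otimes{\textstyle\bigwedge^{a-1}}B_{k-1}^*)\to
B^*\otimes{\textstyle\bigwedge^{a-1}}B^*\to{\textstyle\bigwedge^a}B^* .\]
Their composite is multiplication by $a$, as one sees on reduced subschemes. Use
this for the first factor of $\Lambda$, filter the pull-backs of the other
factors, and note that $\psi^*\cO(1)=\phi^*\cO(1)\otimes\cL$. We find that
$R\Gamma(H_k,\cO(1)\otimes\Lambda)$ is a direct summand of a complex with graded
pieces
\[ R\Gamma(H_{k-1}\times V,\ \cO(1)\otimes\Lambda''\otimes R\phi_*\cL^{1-l}),
\qquad1\le l\le w .\]
Here $\Lambda''$ is obtained by lowering $l$ of the $a_i$ by one.

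For $l\le2$ we have $R\phi_*\cL^{1-l}=\cO$. This proves part 1 by induction. For
$l\ge3$ the complex $R\phi_*\cL^{1-l}=\Sym^{l-2}I^\vee$ has terms
\[ {\textstyle\bigwedge^{t_-}}B^*\otimes\Sym^{t_0}(B^*\otimes V)\otimes
{\textstyle\bigwedge^{t_+}}(B^*\otimes\det V),\qquad t':=t_-+t_0+t_+\le l-2 .\]
Such a term lies in degree $t=t_+-t_-$, and its constant factors have weight
$-(t+t')$. So each piece is built from summands of copies of
$R\Gamma(H_{k-1},\cO(1)\otimes\Lambda')\otimes\C[V]$, shifted in degree by $t$ and
in weight by $-(t+t')$. The new product $\Lambda'$ has size $N'=N-l+t'\le N-2$
and contains the factor $\bigwedge^{t_+}B^*$. Let $w'$ be its number of factors.

We prove part 2 by induction. Pieces with $l\le2$ increase neither $N$ nor $w$,
so let $l\ge3$. If $w'\le2$, the term contributes only in degree $t\le w-2$. If
$w'\ge3$ and $t\le1$, it contributes in degrees at most $1+(N'-2)\le N-3$. If
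$w'\ge3$ and $t\ge2$, then $t_++2\le N'\le N-2\le4$. This forces $N=6$, $N'=4$,
$w'=3$ and $t=2$, and the degree is at most $2+1=N-3$.

For part 3 we repeat the descent until $k=1$ or $N=0$. A contribution to $H^i$
comes from a chain of steps with $\sum t=i$, and its weight is at least
$-i-\sum t'$. Steps with $t'=0$ increase neither $N$ nor $w$. A step with $t'>0$
lowers $N$ by at least $2$. So the first such step has $t'\le w-2$, the second
has $t'\le N-4$, and there is no third.
\end{proof}

Put $\cF^b=\cO(1)\otimes\bigwedge^b(V^*\otimes B^*)$ and
\[ H^i(k,b,s)=H^i(H_k,\cF^b\otimes(B^*)^{\otimes s}).\]

\begin{lem}\label{table}
Let $k+b\le7$, $i\ge s$ and $i>0$. If $H^i(k,b,s)\ne0$, then one of the following
holds.
\begin{enumerate}
\item $(k,b,s,i)=(3,4,1,2)$, and the group is $\C[V]$ as a graded space.
\item $i=s=1$. If moreover $k\ge4$, all weights are positive.
\item $i=s\ge2$, and all weights are at least $4-3s$.
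\end{enumerate}
\end{lem}

\begin{proof}
Here Lemma~\ref{recursion} applies with $N=b+s$, $w\le s+\min(b,2)$ and an
additional weight $b$. We have $s\le i\le k-1$, so $N\le6$. Part 1 of that lemma
excludes $s=0$. Part 2 shows that $b\ge2$, and that $i>s$ requires $b\ge4$. In
the latter case $k\le3$, which leaves only $(k,b,s,i)=(3,4,1,2)$. For $i=s\ge2$,
part 3 bounds the weights below by $b-2s-(b+s-4)=4-3s$.

For $s=1$ we can be exact. We have
$R\Gamma(H_k,\cF^b\otimes B^*)=R\Gamma(H',\psi^*\cF^b\otimes\cL^{-1})$. The bundle
on the right has graded pieces
$\bigwedge^cV^*\otimes\phi^*\cF^{b-c}\otimes\cL^{-c}$ with $c=0,1,2$. The only
higher direct image of $\cO$, $\cL^{-1}$ and $\cL^{-2}$ under $\phi$ is
$R^1\phi_*\cL^{-2}=\mathcal Ext^1(I,\cO)$. Its direct image on $H_{k-1}$ is
$B^*\otimes\det V$. As the bundles $\cF^{b-c}$ have no higher cohomology, we get
graded isomorphisms
\[ H^i(k,b,1)\cong H^{i-1}(k-1,b-2,1)\qquad(i\ge1).\]
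So $H^2(3,4,1)\cong H^0(1,0,1)=\C[V]$. Also $H^1(k,b,1)\cong H^0(k-1,b-2,1)$.
Restricting to reduced subschemes and using Hartogs' theorem, we can view the
elements of this last group as polynomial forms on $V^{k-1}$ that are alternating
in $k-2$ of the points. For $k\ge4$ such forms have positive weight.
\end{proof}

\begin{thm}\label{directimages}
Let $k\ge1$ and $k+q\le7$. Then $\pd R\pi_*\cE_k^q\le k+q$. The sheaves
$R^i\pi_*\cE_k^q$ with $i>0$ vanish, with the single exception
\[ R^1\pi_*\cE_3^4\cong F_*\cO_\Sigma^{\,3}.\]
\end{thm}

\begin{proof}
We take direct images first to $\Sym^kV'\times Y$, where they are obtained from
the algebraic cohomology of $H_k$ by flat base change. The image of $H_k(F)$ in
this space is finite over $Y$.

\textit{Projective dimension.} By Grothendieck duality and Lemma~\ref{hilb}, we
must show that $R^i\pi_*(\cO(2)\otimes\bigwedge^q\cT)=0$ for $i>q$.
By~\eqref{dP}, $\bigwedge^q\cT$ has a right resolution of length $q$ by summands
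of sums of bundles $B^{\otimes l}$ with $l\le q$. In view of the Koszul resolution
of $H_k(F)$, it suffices that
\[ \cO(2)\otimes B^{\otimes l}\otimes{\textstyle\bigwedge^{c_1}}B^*\otimes
{\textstyle\bigwedge^{c_2}}B^*\otimes{\textstyle\bigwedge^{c_3}}B^*,
\qquad c_1\ge c_2\ge c_3,\]
has no cohomology on $H_k$ above degree $s=c_1+c_2+c_3$. We may assume that
$s\le k-2$. Then $s+l\le5$, and so $c_3\le1$. The bundle equals
$\bigwedge^{k-c_1}B\otimes\bigwedge^{k-c_2}B\otimes B^{\otimes l}\otimes
\bigwedge^{c_3}B^*$. For $c_3=0$ Haiman's theorem applies. For $c_3=1$ we have
$s\ge3$ and $l\le2$. We write $B^*=R\psi_*\cL^{-1}$ and filter on $H'$. The pieces
are products of exterior powers of $B_{k-1}$ with $\cL^a$, where $-1\le a\le3$.
The complex $R\phi_*\cL^a$ consists of summands of sums of tensor powers of
$B_{k-1}$, in degrees at most $3$. By Haiman's theorem there is no cohomology
above degree $3\le s$.

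\textit{Vanishing.} Tensor the Koszul complex of $H_k(F)$ with $\cO(1)$ and with
the $q$-th exterior power of the complex dual to~\eqref{dP}. This resolves
$\cE_k^q$ by the bundles
\begin{equation}\label{res}
{\textstyle\bigwedge^c}(U^*\otimes B^*)\otimes\Sym^a(U^*\otimes B^*)\otimes\cF^b
\otimes\Omega_Y^{q-a-b},
\end{equation}
placed in homological degree $s=a+c$. We obtain a spectral sequence
$E_1^{-s,i}\Rightarrow R^{i-s}\pi_*\cE_k^q$. Its terms are summands of sums of the
groups $(U^*)^{\otimes s}\otimes H^i(k,b,s)\otimes\Omega_Y^\bullet$ with $b\le q$.
By Lemma~\ref{table}, the only nonzero term with $i>s$ occurs for $(k,q)=(3,4)$.
It is $E_1^{-1,2}=U^*\otimes H^2(3,4,1)\otimes\cO_Y$, and it comes from
$(c,a,b)=(1,0,4)$. This proves the vanishing, and shows that $\cR=R^1\pi_*\cE_3^4$
is the cokernel of $E_1^{-2,2}\to E_1^{-1,2}$.

\textit{The exceptional term.} Translations split $H_3$ as the product of $V$,
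recording the barycentre, and the locus of centred subschemes. So each group
$H^2(3,b,s)$ is the tensor product of $\C[V]$ with its translation invariant part.
For $H^2(3,4,1)$ this part is one-dimensional of weight $0$. Hence symmetric
functions on $V^3$ act on $H^2(3,4,1)=\C[V]$ through the narrow diagonal, and
$E_1^{-1,2}=U^*\otimes\cO_{V'\times Y}$. Let $\mathcal I$ be the ideal generated
by the components of $P$ and their first and second derivatives along $V$. It is
the ideal of $\Sigma$ in $V'\times Y$. We must show that the image of
$E_1^{-2,2}$ is $U^*\otimes\mathcal I$.

Only two of the bundles~\eqref{res} contribute to this image. The one with
$(c,a,b)=(2,0,4)$ maps by contraction with $P$, and the one with
$(c,a,b)=(1,1,3)$ maps by multiplication with $dP$. Thus a translation invariant
class $\gamma$ of weight $-e$ in $H^2(3,4,2)$ or $H^2(3,3,2)$ defines a linear map
$\partial_\gamma:\C[V]\to\C[V]$, which is applied to the components of $P$. This
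map commutes with translations and lowers degrees by $e$. So it is a homogeneous
differential operator of order $e$ with constant coefficients. By
Lemma~\ref{table} we have $e\le2$. Hence the image lies in $U^*\otimes\mathcal I$.

For the converse, let $P_i$ be a component of $P$. The function
$P_i(x_1)+P_i(x_2)+P_i(x_3)$ vanishes on $H_3(F)$ and acts on $E_1^{-1,2}$ as
$3P_i$. So $U^*\otimes P_i$ lies in the image. For $\gamma\in H^2(3,3,2)$ the two
factors $U^*$ in~\eqref{res} are independent, so the image contains
$U^*\otimes\partial_\gamma P_i$. The operators $\partial_\gamma$ form a
$GL(V)$-invariant space. It is therefore enough to find nonzero ones of orders
$1$ and $2$.

Let $T$ be the surface of pairs of ideals $I_3\subset I_2$ of colengths $3$ and
$2$, supported at the origin. Put $\cL_2=\fm/I_2$ and $\cL_3=I_2/I_3$. Then $T$
is the projectivization of $I_2/\fm I_2$ over $\mathbb P^1$. This bundle has
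graded pieces $\cL_2^{-1}$ and $\cL_2^2$, and $\cL_2=\cO_{\mathbb P^1}(1)$. So
$\omega_T=\cL_2^{-1}\cL_3^{-2}$. The map $T\to H_3$ is an isomorphism onto its
image away from one point of the image. Hence it induces a surjection on $H^2$
of any vector bundle. The subbundles $\fm/I_3$ and $\cL_3$ of $B$ give a
surjection
\[ \cF^4\otimes B^*|_T\to\cO(1)\otimes
{\textstyle\bigwedge^4}(V^*\otimes(\fm/I_3)^*)\otimes\cL_3^{-1}\cong\omega_T .\]
On $H^2(3,4,1)=\C[V]$ it induces a nonzero functional which kills $\fm$, that is,
a multiple of evaluation at $0$. Now let $g$ be a nonzero form of degree $1$ or
$2$. Compose this surjection with the map
$\cF^3\otimes B^*\otimes B^*\to\cF^4\otimes B^*$ defined by $dg$. The composite is
nonzero at every point of $T$ where $\fm\cdot\partial_vg\not\subset I_3$ for some
$v$, and a general point has this property. By Serre duality on $T$ the composite
is nonzero on $H^2$. So $(\partial_\gamma g)(0)\ne0$ for some $\gamma$, as
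required.
\end{proof}

\begin{thm}\label{weights}
Let $F=F_0$. Then $R^1\pi_*\cE_3^4$ is concentrated in weight $3$. If $k\ge4$ and
$k+q=7$, every section of $\pi_*\cE_k^q$ of weight $3$ is the restriction of an
alternating polynomial form on $X^k$.
\end{thm}

\begin{proof}
The spectral sequence of the previous proof is now algebraic and graded. The
space $U^*$ has weight $3$, and $\Omega_Y^\bullet$ has nonnegative weights. As
$\Sigma(F_0)$ is a reduced point, $R^1\pi_*\cE_3^4=U^*$. This is the first claim.

For $k\ge4$ the module $\pi_*\cE_k^q$ is filtered by subquotients of the terms
$E_1^{-s,s}$. By Lemma~\ref{table} their weights are at least $3+1$ for $s=1$, and
at least $3s+(4-3s)=4$ for $s\ge2$. So a section of weight $3$ comes from
$E_1^{0,0}=\bigoplus_bH^0(H_k,\cF^b)\otimes\Omega_Y^{q-b}$. On reduced subschemes
a section of $\cF^b$ is an alternating $b$-form on the complement of the fat
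diagonal of $V^k$. That diagonal has codimension two, so the form is polynomial.
\end{proof}

\end{document}
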